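\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dz}[1]{\Vert #1\Vert_{\mathbb Z}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\mm}{\mathfrak m}

\begin{document}
\title[Large time-periodic solutions of prescribed frequency]{Large time-periodic solutions of prescribed frequency to the cubic conformal wave equation on $\mathbb S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic conformal wave equation on $\mathbb R\times\mathbb S^3$ has infinitely many smooth, spherically symmetric solutions of a prescribed period, odd across the equator and with unbounded energies. The frequency may be any positive rational number, or any irrational one outside a set of Hausdorff dimension zero. For almost every frequency the prescribed period can be taken minimal. Ficek and Maliborski had obtained three solutions of frequency $23/8$ with computer assistance. Our proof uses no computer. It combines a variational problem at the critical Strichartz exponent with a small divisor construction that is uniform in the frequency.
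\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model}
The defocusing conformal wave equation on the Einstein cylinder is $\partial_t^2\phi-\Delta_{\mathbb S^3}\phi+\phi+\phi^3=0$. Let $x\in[0,\pi]$ be the distance from a pole. A spherically symmetric solution of frequency $\Omega>0$ has the form $\phi=w(\Omega t,x)$, where
\begin{equation}\label{eq:main}
\Omega^2\partial_\tau^2w-\partial_x^2w-2\cot x\,\partial_xw+w+w^3=0\,,\qquad w(\tau+2\pi,x)=w(\tau,x)\,.
\end{equation}
It conserves the energy
\[
E[w]=\int_0^\pi\Big[\tfrac12\Omega^2(\partial_\tau w)^2+\tfrac12(\partial_xw)^2+\tfrac12w^2+\tfrac14w^4\Big]\sin^2x\,dx\,.
\]
We call a solution \emph{admissible} if it is smooth on $\mathbb S^1\times\mathbb S^3$ and
\[
w(-\tau,x)=w(\tau,x)\,,\qquad w(\tau+\pi,x)=w(\tau,\pi-x)=-w(\tau,x)\,.
\]
This is the symmetry class of \cite{FM26}. Oddness across the equator is the Dirichlet condition on anti-de Sitter space, and it excludes the explicit solutions that do not depend on $x$.

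\subsection{Main result}

\begin{theorem}\label{thm:main}
There is a set $\mathcal E$ of Hausdorff dimension zero, containing no rational number, such that for every $\Omega\in(0,\infty)\setminus\mathcal E$ Eq.~\eqref{eq:main} has a sequence of admissible solutions $w^{(i)}$ with $E[w^{(i)}]\to\infty$. For Lebesgue almost every $\Omega>0$ they can all be chosen with minimal period $2\pi$.
\end{theorem}

We do not know whether $\mathcal E$ can be taken empty. For rational $\Omega$ the minimal periods of our solutions are proper fractions of $2\pi$. They are not rescalings of one solution: unlike the cubic string, Eq.~\eqref{eq:main} has no scaling symmetry.

\subsection{Previous work}
Small solutions were constructed for a null set of frequencies in \cite{CS24,BLS24}, and for Cantor sets of positive measure near the linear frequencies in \cite{Sil24}. Ficek and Maliborski found large solutions numerically \cite{FM25}. In \cite{FM26}, the work closest to ours, they validated three of them at $\Omega=23/8$. Their method treats one numerical approximation at a time and requires $\Omega=(2p+1)/q$. It also locates each solution very precisely, which ours does not.

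Variational constructions for rational periods begin with the work of Rabinowitz \cite{Rab78} and of Brezis, Coron and Nirenberg \cite{BCN80} on the string. The extensions to spheres known to us \cite{Zho87,Kim09,MW25} give weak solutions and rely on a compact embedding. The cubic equation on $\mathbb S^3$ is exactly the conformal case, in which that compactness fails, even in spherical symmetry.

\subsection{Novel aspects}
For rational frequencies we use the dual formulation of \cite{BCN80}. We restore compactness by a strict inequality, as Aubin \cite{Aub76} and Brezis and Nirenberg \cite{BN83} did for elliptic problems. The main new ingredient is an explicit bound for waves concentrating at the pole. It is obtained by multiplying reproducing kernels, a device familiar from sharp inequalities for holomorphic functions \cite{Bur87}.

For irrational frequencies we perturb stationary states of the conformal flow of \cite{BCE17}, using the separation of singular sites as in \cite{CW93,BB06}. Our estimates do not deteriorate with the index of the dominant mode, so the solutions can have any large energy scale. Minimal periods come from states with two dominant modes, like those on the branches described in \cite{FM24,FM25}.

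\subsection{Outline}
Section~\ref{sec:frame} reduces Theorem~\ref{thm:main} to three statements about high frequencies. Section~\ref{sec:est} proves the strict inequality, and Section~\ref{sec:rat} applies it to rational frequencies. Section~\ref{sec:irr}, which is independent of these two, treats irrational frequencies.

\section{Framework and strategy of the proof}\label{sec:frame}

\subsection{Preliminaries}
We write $\dz{\cdot}$ for the distance to the nearest integer. For an odd integer $k\ge1$ put
\[
\omega=k\Omega\,,\quad s=k\tau\,,\quad y=\omega x\,,\quad Y=\frac{\pi\omega}2\,,\quad \varrho(y)=\omega\sin\frac y\omega\,,\quad u=w\sin x\,.
\]
Then $2y/\pi\le\varrho\le y$ on $(0,Y)$, and on a hemisphere Eq.~\eqref{eq:main} becomes
\begin{equation}\label{eq:u}
\partial_y^2u-\partial_s^2u=\varrho^{-2}u^3\,,\qquad u(s,0)=u(s,Y)=0\,.
\end{equation}
The symmetries in time say that $u$ is a series in $\cos\nu s$ with $\nu\in\Gamma=\{\frac1k,\frac3k,\frac5k,\dots\}$. For every $s$,
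\begin{equation}\label{eq:E}
E[w]\ge\omega\int_0^Y(\partial_su)^2\,dy\,.
\end{equation}

\begin{lemma}\label{lem:smooth}
If such a series solves \eqref{eq:u} and $|\partial_s^nu|\le C_ny$ for all $n\ge0$, then it defines an admissible solution.
\end{lemma}
\begin{proof}
The odd extension of $w$ solves \eqref{eq:main} away from the poles, and all its time derivatives are bounded. Points of $\mathbb S^3$ are removable for bounded functions with bounded Laplacian. Hence $\Delta w=\Omega^2\partial_\tau^2w+w+w^3$ on $\mathbb S^3$. Apply elliptic regularity to this equation and its time derivatives.
\end{proof}

A Green function of $\partial_y^2+\nu^2$ vanishing at $y=0$ is
\[
K^0_\nu(y,y')=-\nu^{-1}\sin(\nu\min\{y,y'\})\cos(\nu\max\{y,y'\})\,.
\]
It satisfies $|K_\nu^0|\le\min\{y,y',1/|\nu|\}$. The Dirichlet Green function on $(0,Y)$ is
\[
K_\nu=K^0_\nu+\nu^{-1}\cot(\nu Y)\sin\nu y\,\sin\nu y'\,.
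\]
If $\sin\nu Y=0$, we call $\nu$ \emph{resonant} and set $K_\nu=K_\nu^0$. In that case $K_\nu F$ vanishes at $Y$ if and only if $\int_0^YF\sin\nu y\,dy=0$.

Let $K^0$, $K$ and $D$ act on the harmonic $e^{i\nu s}$ by the kernels $K^0_\nu$, $K_\nu$ and $(i\nu)^{-1}\sin\nu y\sin\nu y'$. In space-time, $K^0$ and $D$ have the kernels
\begin{equation}\label{eq:kernels}
-\tfrac14\one_{\{|y-y'|<|s-s'|<y+y'\}}\,,\qquad \tfrac14\operatorname{sgn}(s-s')\one_{\{|y-y'|<|s-s'|<y+y'\}}\,.
\end{equation}

\subsection{Functional setting}
Here and in Sections~\ref{sec:est} and \ref{sec:rat} we take $k=1$ and a large $\omega\in d+2\mathbb N$, where
\begin{equation}\label{eq:d}
d=1/q\quad(q\ge1)\qquad\text{or}\qquad d=2/q\quad(q\ge1\text{ odd})\,.
\end{equation}
Functions on the strip $0<y<Y$ change sign under $s\mapsto s+\pi$ and are integrated over $0<s<\pi$. We also use the half-plane $\mathbb R\times(0,\infty)$, with $\varrho=y$ and no periodicity. In both cases let $d\mm=\varrho^{-2}ds\,dy$ and
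\[
\Vert F\Vert=\Vert\varrho^2F\Vert_{L^{4/3}(\mm)}=\Big(\iint|F|^{4/3}\varrho^{2/3}\Big)^{3/4},\qquad \Vert u\Vert_*=\Vert u\Vert_{L^4(\mm)}\,.
\]
These norms are dual for the pairing $\jp{u,F}=\iint uF\,ds\,dy$. Let $X$ be the space of real $F=\sum_{l\text{ odd}}F_l(y)e^{ils}$ on the strip with $\Vert F\Vert<\infty$ and $\int_0^YF_l\sin ly\,dy=0$ for all resonant $l$. No odd $l$ is resonant if $d=1/q$. If $d=2/q$, the resonant ones are the odd multiples of $q$.

Put $\gamma_r=1$ in the first case of \eqref{eq:d} and $\gamma_r=1-2r/q$ in the second. For odd $l$, the sum $\sum_{r=1}^{q-1}\gamma_re^{i\pi drl}$ vanishes if $l$ is resonant and equals $i\cot lY$ otherwise. Thus, with $T_hF(s,y)=F(s+h,y)$,
\begin{equation}\label{eq:K}
K=K^0+\sum_{r=1}^{q-1}\gamma_rT_{\pi dr}D\,.
\end{equation}

\begin{lemma}\label{lem:bdd}
On the half-plane $\Vert K^0F\Vert_*\le C\Vert F\Vert$. On the strip $\Vert KF\Vert_*\le C_q\Vert F\Vert$ uniformly in $\omega$, and $K\one_{y>\delta}$ is compact in these norms for every $\delta>0$.
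\end{lemma}
\begin{proof}
Regard the operators as acting on $f=\varrho^2F$. They map $L^1(\mm)$ to $L^\infty$, because the kernels \eqref{eq:kernels} and their alternating sums over periods are bounded. They are bounded on $L^2(\mm)$ by Hardy's inequality, since $|K_\nu|\le C_q\min\{y,y',1/|\nu|\}$. Interpolation gives the two bounds. The Hilbert--Schmidt norm of $K_l\one_{y>\delta}$ is $O(|l|^{-1/2})$, so $K\one_{y>\delta}$ is compact on $L^2(\mm)$. Compactness survives the interpolation \cite{Kra60}.
\end{proof}

\subsection{Proof of the main result}
We shall prove the following three statements.

\begin{theorem}\label{thm:rat}
For each $d$ in \eqref{eq:d} there is $c>0$ such that, for all large $\Omega\in d+2\mathbb N$, Eq.~\eqref{eq:main} has an admissible solution with $E\ge c\Omega$.
\end{theorem}

\begin{theorem}\label{thm:one}
There are $\alpha\in(0,1)$ and $c>0$ with the following property. Let $\vartheta\ge1$ and $\kappa=1/(6\vartheta)$. For every large integer $a$ there is a set $B_a^\vartheta$, consisting of at most $l$ intervals of length $\exp(-l^{\kappa/4})$ for each integer $l\ge a^{1/4}$, such that Eq.~\eqref{eq:main} has an admissible solution with $E\ge c\Omega^2$ whenever $\Omega\notin B_a^\vartheta$ and
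\[
|\Omega/2-a-\alpha|\le a^{-3/4}\,,\qquad \dz{l\Omega/2}\ge(al)^{-\vartheta}\quad\text{for all }l\ge1\,.
\]
\end{theorem}

\begin{theorem}\label{thm:two}
For every compact interval $I\subset(0,\infty)$ there is $c>0$ with the following property. Let $k$ be large and odd, $\gcd(a,k)=1$ and $2a/k\in I$. Then, for all $\Omega$ in a subset of $(\frac{2a}k,\frac{2a}k+\frac1{4k^2})$ of measure at least $ck^{-2}$, Eq.~\eqref{eq:main} has an admissible solution with minimal period $2\pi$ and $E\ge ck$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $k$ is odd and $w$ is admissible for the frequency $k\Omega$, then $w(k\tau,x)$ is admissible for $\Omega$ and has the same energy.

Let $\Omega=P/q$ in lowest terms. If $P$ is odd, take $kP\equiv1\pmod{2q}$. If $P$ is even, take $k$ odd with $kP/2\equiv1\pmod q$. In both cases infinitely many odd $k$ satisfy $k\Omega\in d+2\mathbb N$, and Theorem~\ref{thm:rat} applies.

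Next, let $\Omega\in[1/n,n]$ be irrational and not a Liouville number. By Kronecker's theorem \cite[Theorem 440]{HW}, there are infinitely many $j\ge1$ with $\dz{j\Omega+\Omega/2-\alpha}<3/j$. For large $k=2j+1$, the frequency $k\Omega$ then satisfies both inequalities of Theorem~\ref{thm:one}, with some $a\ge k/(3n)$ and an integer $\vartheta$ depending only on $\Omega$. So we obtain the required sequence unless $\Omega$ belongs to infinitely many of the sets $k^{-1}B_a^\vartheta$, $k\le3na$. Such $\Omega$ form a set of Hausdorff dimension zero, because
\[
\sum_a a\sum_{l\ge a^{1/4}}l\exp(-t\,l^{\kappa/4})<\infty\qquad\text{for every }t>0\,.
\]
Let $\mathcal E$ consist of the irrational points of these sets, for all $n$ and $\vartheta$, together with the Liouville numbers, which also have dimension zero.

Finally, for large $Q$ a subinterval $I'\subset I$ contains at least $c_0|I'|Q^2$ points $2a/k$ as in Theorem~\ref{thm:two} with $Q\le k\le2Q$, where $c_0>0$ is absolute. The attached intervals are disjoint. Hence, for each $k_0$, the union of the sets from Theorem~\ref{thm:two} over $k\ge k_0$ fills a fixed proportion of every $I'$. By the Lebesgue density theorem it has full measure in $I$. Intersecting over $k_0$ gives the last assertion.
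\end{proof}

\section{Operator estimates}\label{sec:est}

\subsection{Bounds for \texorpdfstring{$K^0$}{K0}}
In this subsection we work on the half-plane. Let $\hat F$ be the unitary Fourier transform in $s$, and put
\[
\mathcal Q(F)=\int_{\mathbb R}\Big|\int_0^\infty\hat F(\nu,y)\sin\nu y\,dy\Big|^2\frac{d\nu}{|\nu|}\,.
\]
Then $|\jp{DF,F'}|^2\le\mathcal Q(F)\mathcal Q(F')$. The first inequality below is a radial form of Foschi's sharp Strichartz estimate \cite{Fos07}.

\begin{lemma}\label{lem:half}
For real $F$ we have $\mathcal Q(F)\le\frac{\sqrt3}4\Vert F\Vert^2$ and
\[
\jp{K^0F,F}\le\sqrt{0.066}\,\Vert F\Vert^2\,,\qquad \jp{K^0F,F}\le\sqrt{0.016}\,\Vert F\Vert^2+C\mathcal Q(F)\,.
\]
\end{lemma}
\begin{proof}
By density we may take $F\in C_c^\infty$. Put $f=y^2F$ and $\phi_j(y)=\sqrt{\pi y/2}\,J_{j+1/2}(y)$, and let $P_j,Q_j$ be the Legendre functions. We use two classical integrals \cite[\S13.41, \S13.22]{Wat44}. For $j\equiv j'\pmod2$ and $\operatorname{Re}z>0$,
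\begin{gather*}
\int_0^\infty\phi_j\phi_{j'}\frac{dy}{y^2}=\frac{\pi\,\delta_{jj'}}{2(2j+1)}\,,\\
\int_0^\infty\phi_j(\nu y)\phi_j(\nu y')e^{-\nu z}\frac{d\nu}\nu=\frac12Q_j\Big(\frac{y^2+y'^2+z^2}{2yy'}\Big)\,.
\end{gather*}
Let $\mathcal H_j\subset L^2(\mm)$ consist of the functions $U_j=\int_0^\infty\psi_j(\nu)\phi_j(\nu y)e^{i\nu s}d\nu/\nu$, for which $\Vert U_j\Vert_2^2=\frac{\pi^2}{2j+1}\int|\psi_j|^2d\nu/\nu$. Spaces with indices of equal parity are orthogonal. The projection $\Pi_j$ onto $\mathcal H_j\oplus\overline{\mathcal H_j}$ satisfies
\[
\Vert\Pi_jf\Vert_2^2=\frac2\pi(2j+1)\int_{\mathbb R}\Big|\int\hat F(\nu,y)\phi_j(|\nu|y)\,dy\Big|^2\frac{d\nu}{|\nu|}\,.
\]
In particular $\mathcal Q(F)=\frac\pi2\Vert\Pi_0f\Vert_2^2$. Let $N_n=\{n-1,n+1,n+3,\dots\}$, and for $n=2,3$ set
\[
B_n(F)=\sum_{j\in N_n}\frac{\Vert\Pi_jf\Vert_2^2}{j(j+1)}\,.
\]

\emph{Step 1: comparison of $K^0$ with $B_n$.} We claim that $\jp{K^0F,F}\le B_2(F)$, and that $\jp{K^0F,F}\le B_3(F)$ if $\mathcal Q(F)=0$. By Plancherel's theorem and scaling it suffices to treat $\nu=1$ and a real function $F(y)$. Put $G(\xi)=\int F(y)(\cos\xi y-\cos y)dy$ if $n=2$, and $G(\xi)=\int F(y)\sin\xi y\,dy$ if $n=3$. In both cases $G(1)=0$. From $\mathrm{p.v.}\int_0^\infty\frac{\cos\xi y}{1-\xi^2}d\xi=\frac\pi2\sin|y|$ we get
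\[
\frac\pi2\jp{K_1^0F,F}=\int_0^\infty\frac{G^2\,d\xi}{1-\xi^2}\le\int_0^1\frac{G^2\,d\xi}{1-\xi^2}=\sum_{j\in N_n}\frac{2j+1}{j(j+1)}\Big(\int_0^1GP_j'\,d\xi\Big)^2.
\]
The last equality is Parseval's identity for the $P_j'$ with the weight $1-\xi^2$. Integration by parts in $\phi_j(y)=\frac y2(-i)^j\int_{-1}^1P_j(\xi)e^{i\xi y}d\xi$ gives $\int_0^1GP_j'=\pm\int F\phi_j$. This proves the claim.

\emph{Step 2: bounds for $B_n$.} Elements of $\mathcal H_j$ extend to $\operatorname{Im}s>0$. There $\mathcal H_j$ has the reproducing kernel
\[
\frac{2j+1}{2\pi^2}Q_j(Z)\,,\qquad Z=\frac{y^2+y'^2-(s-\bar s')^2}{2yy'}\notin[-1,1]\,.
\]
By Lemma~\ref{lem:coef} in the Appendix, $Q_0^n=\sum_{j\in N_n}(2j+1)\lambda_j^{(n)}Q_j$ with bounded positive $\lambda_j^{(n)}$. The Hilbert space with kernel $Q_0(Z)^n$ therefore consists of the sums $U=\sum_{j\in N_n}U_j$ with finite norm
\[
[U]_n^2=\sum_j\frac{\Vert U_j\Vert_2^2}{2\pi^2\lambda_j^{(n)}}\,.
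\]
Pointwise multiplication is contractive into the space whose kernel is the product of the kernels \cite[\S I.8]{Aro50}. Thus $[U^m]_{mn}\le[U]_n^m$.

Let $n\in\{2,3\}$, and let $U$ be a finite sum with $\psi_j\in C_c^\infty(0,\infty)$, normalised by $\sum j(j+1)\Vert U_j\Vert_2^2=1$. With the constants $\beta_n,S_n,S_n'$ of Lemma~\ref{lem:coef}, we have $[U]_n^2\le(2\pi^2\beta_n)^{-1}$ and
\[
\int|U|^4d\mm\le2\pi^2S_{2n}[U]_n^4\,,\qquad\Big|\int U^3\bar U\,d\mm\Big|\le(2\pi^2S'_{3n})^{1/2}[U]_n^3\,.
\]
The second bound uses that $N_{3n}\subset N_n$. Also $\int U^4d\mm=0$, since $U$ has only positive frequencies. Expanding $(U+\bar U)^4$ and using duality, we obtain $B_n(F)\le b_n\Vert F\Vert^2$, where
\[
b_n^2=\frac1{8\pi^2}\Big(\frac{6S_{2n}}{\beta_n^2}+8\sqrt{\frac{S_{3n}'}{\beta_n^3}}\,\Big)\,,\qquad b_2^2<0.066\,,\qquad b_3^2<0.0156\,.
\]
For $U\in\mathcal H_0$ the same argument gives $\int|U|^4d\mm\le\Vert U\Vert_2^4/(2\pi^2)$, while $U^3\perp U$ because $0\notin N_3$. Hence $\Vert\Pi_0f\Vert_2^2\le\frac{\sqrt3}{2\pi}\Vert F\Vert^2$. This proves the first two inequalities.

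\emph{Step 3: removal of the condition $\mathcal Q(F)=0$.} Fix $\zeta\in C_c^\infty(0,\infty)$ with $\int\zeta\sin y\,dy=1$, and define $F'$ by $\hat F'=|\nu|\zeta(|\nu|y)\int\hat F(\nu,y')\sin|\nu|y'\,dy'$. Then $\Vert y^2F'\Vert_2^2=C\mathcal Q(F)$ and $\mathcal Q(F-F')=0$, so Step~1 applies to $F-F'$ with $n=3$. The forms $B_2$, $B_3$ and $B_2-\jp{K^0\cdot,\cdot}$ are nonnegative, and they are bounded for $f$ in $L^2(\mm)$ as well as in $L^{4/3}(\mm)$. The Cauchy--Schwarz inequality for these forms gives
\[
\jp{K^0F,F}\le b_3\Vert F\Vert^2+C\Vert F\Vert\mathcal Q(F)^{1/2}+C\mathcal Q(F)\,.
\]
Since $b_3^2<0.016$, the last inequality follows.
\end{proof}

\subsection{Upper bound for \texorpdfstring{$K$}{K} on concentrating sequences}
We return to the strip and define $\Lambda_\infty>0$ by
\[
\Lambda_\infty^2=0.066+\tfrac3{16}\big(d^{-1}-1\big)\quad\text{if }d\le1\,,\qquad\Lambda_\infty^2=0.016\quad\text{if }d=2\,.
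\]

\begin{lemma}\label{lem:upper}
If $F_n\rightharpoonup0$ in $X$ and $\Vert F_n\Vert\le1$, then $\limsup\jp{KF_n,F_n}\le\Lambda_\infty$.
\end{lemma}
\begin{proof}
Fix a small $\delta>0$. After translating each $F_n$ in time, we may assume by averaging that the set $\{\operatorname{dist}(s,\frac\pi q\mathbb Z)<3\delta\}$ contributes $O(\delta)$ to $\Vert F_n\Vert^{4/3}$. For $0\le i<q$ let $\chi_i(s)$ be a smooth cutoff, supported in $[\frac{\pi i}q+2\delta,\frac{\pi(i+1)}q-2\delta]$ and equal to $1$ at distance $\delta$ from the ends. Regard $F_{n,i}=\chi_i\one_{y<\delta}F_n$ as a function on the half-plane, with norm $x_i$. Then $\sum x_i^{4/3}\le1+O(\delta)$.

By Lemma~\ref{lem:bdd}, discarding the rest of $F_n$ changes $\jp{KF_n,F_n}$ by $O(\delta^{3/4})+o(1)$. For $y,y'<\delta$ the kernels \eqref{eq:kernels} vanish unless $|s-s'|<2\delta$. So in \eqref{eq:K} the term $K^0$ couples each piece only to itself, and the $r$th term couples the piece $i$ only to the piece $i+dqr$ modulo $q$. By Lemma~\ref{lem:half}, the total is at most
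\[
\sqrt{0.066}\sum_ix_i^2+\frac{\sqrt3}4\sum_{i,r}|\gamma_r|x_ix_{i+dqr}\le\Big(0.066+\frac3{16}\sum_r\gamma_r^2\Big)^{1/2}\Big(\sum_ix_i^{4/3}\Big)^{3/2}.
\]
Here we used Young's inequality on $\mathbb Z/q\mathbb Z$, the residues $dqr$ being distinct and nonzero. The sum $\sum\gamma_r^2$ equals $q-1$ or $(q-1)(q-2)/(3q)$, which is at most $d^{-1}-1$ when $d\le1$. Letting $\delta\to0$ settles this case.

If $d=2$, there is one piece, and it suffices to show that $\mathcal Q(F_{n,0})\to0$. Define the distribution
\begin{equation}\label{eq:I}
\mathcal IF(\xi)=\int\big[F(\xi+y,y)-F(\xi-y,y)\big]\,dy\,.
\end{equation}
On the half-plane $4\mathcal Q(F)=\int|\widehat{\mathcal IF}|^2d\nu/|\nu|$. Every odd $l$ is resonant, so $\mathcal IF_n=0$. Hence $\mathcal IF_{n,0}$ differs from $-\chi_0\mathcal I(\one_{y>\delta}F_n)$ by at most $C_\delta\sum_\pm\int_0^\delta y|F_n(\xi\pm y,y)|dy$, and is therefore bounded in $L^{4/3}$. It has mean zero and support in a fixed interval, and it tends weakly to zero. Its Fourier transform is thus bounded in $L^4$, is uniformly $O(|\nu|)$, and tends to zero pointwise. This gives $\mathcal Q(F_{n,0})\to0$.
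\end{proof}

\subsection{Lower bound for \texorpdfstring{$K$}{K}}
Let $\Lambda$ be the supremum of $\jp{KF,F}$ over all $F\in X$ that are even in $s$ and have $\Vert F\Vert=1$.

\begin{lemma}\label{lem:lower}
For all large $\omega\in d+2\mathbb N$ we have $\Lambda>\Lambda_\infty$.
\end{lemma}
\begin{proof}
Put $\theta=\pi d/2$ and $\phi=\sqrt{\pi y/2}\,J_{d+1/2}(y)$. Then $\phi''+\phi=d(d+1)y^{-2}\phi$, and $\phi$ behaves like $\sin(y-\theta)$ at infinity. Let $y_0$ be the first positive critical point of $\phi/y$. We claim that
\begin{equation}\label{eq:y0}
d(d+1)\le y_0^2\le\frac{d(2d+3)(2d+5)}{3d+5}\,.
\end{equation}
The lower bound follows from $(y^2(\phi/y)')'=(d(d+1)-y^2)\phi/y$. At $y_0$ the ratios $t_\nu=yJ_{\nu+1}/J_\nu$ are positive for $\nu\ge d+\frac12$, and they satisfy $t_\nu(2\nu+2-t_{\nu+1})=y_0^2$. Thus $t_{d+3/2}\ge y_0^2/(2d+5)$. Since $t_{d+1/2}=d$, the upper bound follows.

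Let $\varphi$ equal $y\phi(y_0)/y_0$ for $y<y_0$ and $\phi$ for $y>y_0$. It is $C^1$ and solves $\varphi''+\varphi=V\varphi$, where $V=1$ for $y<y_0$ and $V=d(d+1)y^{-2}$ for $y>y_0$. Integration by parts gives $\int_0^\infty V\varphi\sin y\,dy=\sin\theta$. Comparing at infinity, we find $\varphi=K_1^0(V\varphi)+\cos\theta\sin y$. Since $Y\equiv\theta\pmod\pi$, the kernel $K_1$ does not depend on $\omega$, and on the half-line $\jp{K_1(V\varphi),V\varphi}=\int V\varphi^2$. This holds for $d=2$ too, when $V\varphi$ is orthogonal to $\sin y$.

Take $F=V\varphi\cos s$. By H\"older's inequality, $(\int_0^\pi|\cos s|^{4/3}ds)^{3/2}\le\sqrt{2\pi}$ and
\[
\Big(\int|V\varphi|^{4/3}y^{2/3}\Big)^{3/2}\le W^{1/2}\int V\varphi^2\,,\qquad W=\int V^2y^2=\frac{y_0^3}3+\frac{d^2(d+1)^2}{y_0}\,.
\]
Approximate $V\varphi$ by compactly supported functions, orthogonal to $\sin y$ if $d=2$. As $\varrho\le y$, we get $\liminf_{\omega\to\infty}\Lambda\ge(\pi/8W)^{1/2}$. It remains to check that $W\Lambda_\infty^2<\pi/8=0.392\ldots$. In the range \eqref{eq:y0}, $W$ increases with $y_0$.
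\begin{itemize}
\item If $d=2$, then $y_0^2\le126/11$, so $W<23.6$ and $W\Lambda_\infty^2<0.38$.
\item If $d=1$, then $y_0^2\le35/8$, so $W<5$ and $W\Lambda_\infty^2<0.33$.
\item Otherwise $d\le2/3$ and $y_0^2\le4d$. Then $W\le\frac{73}{18}d^{3/2}$, and
\[
W\Lambda_\infty^2\le\tfrac{73}{18}\sqrt d\,(0.1875-0.1215\,d)<\tfrac{73}{18}\cdot0.09=0.365\,.\qedhere
\]
\end{itemize}
\end{proof}

\section{Rational frequencies}\label{sec:rat}
In this section we prove Theorem~\ref{thm:rat}.

\subsection{Construction of a weak solution}
By Ekeland's principle and the Hahn--Banach theorem, there is a maximising sequence $F_n$ for $\Lambda$ such that
\[
\Lambda(\varrho^2F_n)^{1/3}=KF_n+v_n+o(1)\quad\text{in }L^4(\mm)\,,
\]
where the $v_n$ annihilate $X$ and are bounded in $L^4(\mm)$. Thus $v_n=g_n(s+y)-g_n(s-y)$, and $g_n$ contains only resonant odd harmonics. The bound on $\Vert v_n\Vert_*$ bounds $g_n$ in the Sobolev space $W^{1/4,4}$, which embeds compactly in $L^4$. Together with Lemma~\ref{lem:bdd}, this shows that a subsequence of $F_n$ converges to some $F$ both weakly and almost everywhere.

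We may assume that $\Vert F_n-F\Vert\to t$. The Brezis--Lieb lemma \cite{BL83} gives $\Vert F\Vert^{4/3}+t^{4/3}=1$, and Lemma~\ref{lem:upper} gives $\Lambda\le\Lambda\Vert F\Vert^2+\Lambda_\infty t^2$. Since $\Lambda_\infty<\Lambda$, we have $t=0$. Put $u=\Lambda^{-1/2}(\varrho^2F)^{1/3}$, and from now on write $F=\varrho^{-2}u^3\in X$. Then
\[
u=KF+g(s+y)-g(s-y)\,,\qquad\Vert u\Vert_*^4=\Lambda^{-2}\,.
\]
So $u$ is a nonzero weak solution of \eqref{eq:u}, even in $s$. Here $g=0$ if $d=1/q$, and $g(\xi+\pi/q)=-g(\xi)$ if $d=2/q$.

\subsection{Regularity}
Write $\delta_h=T_h-1$, $\partial=\partial_s$ and $V=\varrho^{-2}u^2$. For a function $G$ on the strip put $G^*(y)=\Vert G(\cdot,y)\Vert_\infty$ and $[G]=\int_0^YG^*dy$. By \eqref{eq:kernels} and \eqref{eq:K},
\begin{equation}\label{eq:sup}
|KG|\le C\int\min\{y,y'\}G^*(y')\,dy'\,,\qquad|\delta_hKG|\le C\int\min\{|h|,y'\}G^*(y')\,dy'\,.
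\end{equation}

\emph{Step 1: one derivative of $F$.} Let $W_h=u^2+uT_hu+(T_hu)^2\ge\frac34u^2$. Since $\delta_hF\in X$,
\[
A_h^2:=\int W_h(\delta_hu)^2d\mm=\jp{\delta_hu,\delta_hF}=\jp{K\delta_hF,\delta_hF}\,.
\]
H\"older's inequality gives $\Vert\one_B\delta_hF\Vert\le\Vert\one_BW_h\Vert_{L^2(\mm)}^{1/2}A_h$ for every set $B$. Suppose that $A_h/|h|\to\infty$ along a sequence $h\to0$. Then $\delta_hF/A_h$ is bounded and tends weakly to zero, and its part near $y=0$ is uniformly small. By Lemma~\ref{lem:bdd}, $\jp{K\delta_hF,\delta_hF}/A_h^2\to0$, which is absurd. Hence $A_h+\Vert\delta_hF\Vert\le C|h|$.

It follows that $\int(F^*)^{4/3}y^{2/3}dy<\infty$. So $KF$ is continuous, and $|KF|\le Cy^{3/4}$ by \eqref{eq:sup}.

\emph{Step 2: one derivative of $g$.} Let $d=2/q$ and $V_1=\min\{V,1\}$. With $\xi_r=\xi+\pi r/q$, put
\[
\overline G(\xi)=\sum_{r=0}^{q-1}\sum_\pm\int_0^YG(\xi_r\pm y,y)\,dy\,.
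\]
We claim that $\overline{V_1}\ge c>0$ almost everywhere; the argument follows an idea of \cite{Rab78}. Otherwise there are points $\xi^n\to\xi^0$ such that all the functions $u(\xi_r^n\pm y,y)$ tend to zero in measure. Since
\[
u(\xi^n+y,y)=KF(\xi^n+y,y)+g(\xi^n+2y)-g(\xi^n)\,,
\]
the numbers $g(\xi^n)$ tend to some $g_0$, and $g(\xi^0+2y)=g_0-KF(\xi^0+y,y)$ for almost every $y$. So $g$ and $u$ have continuous representatives, and $u$ vanishes on all the lines $s\pm y\in\xi^0+\frac\pi q\mathbb Z$. The equation $\partial_y^2u-\partial_s^2u=Vu$ has a bounded potential away from $y=0$. By uniqueness for the Goursat problem, $u=0$ in every interior square cut out by these lines. These squares cover a strip $y_1<y<y_2$. Uniqueness for the Cauchy problem in the variable $y$ now gives $u\equiv0$, a contradiction.

For $\tilde g=\delta_hg$, Step~1 yields
\[
Ch^2\ge\iint V_1\big(\tilde g(s+y)-\tilde g(s-y)\big)^2=\int_0^{\pi/q}\overline{V_1}\,\tilde g^2-2\iint V_1\,\tilde g(s+y)\tilde g(s-y)\,.
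\]
The last term is a compact form on $L^2$. If $\Vert\tilde g\Vert_2/|h|$ tended to infinity along a sequence, $\tilde g/\Vert\tilde g\Vert_2$ would tend weakly to zero, contradicting the claim. Hence $g\in H^1\subset B^{1/2}_{\infty,2}$, that is, $\int\Vert\delta_{2y}g\Vert_\infty^2y^{-2}dy<\infty$. In both cases of \eqref{eq:d} we conclude that $u$ is bounded and continuous, and that $[V]<\infty$.

\emph{Step 3: all derivatives.} We show by induction on $n\ge0$ that
\begin{equation}\label{eq:ind}
|\partial^nu|\le Cy\,,\qquad|\delta_h\partial^nu|+|\delta_h\partial^ng|\le C|h|\,.
\end{equation}
By the lower orders, or by Step~2 if $n=0$, the functions $\partial^nu$ and $\partial^ng$ are bounded and $[\partial^nF]<\infty$. So $KF$ obeys the bounds required of $u$, by \eqref{eq:sup}. It remains to estimate $\tilde g=\delta_h\partial^ng$ when $d=2/q$.

Write $\delta_h\partial^nF=3V\delta_h\partial^nu+G$. In terms of \eqref{eq:I}, the condition $F\in X$ says that $\sum_{r=0}^{q-1}(-1)^r\mathcal IF(\xi_r)=0$. Applying $\delta_h\partial^n$ gives
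\[
\overline V(\xi)|\tilde g(\xi)|\le\sum_{r,\pm}\Big|\int V(\xi_r\pm y,y)\,\tilde g(\xi_r\pm2y)\,dy\Big|+C|h|+C[G]\,.
\]
Split $V$ on the right into a smooth function with compact support in $0<y<Y$, which contributes $O(h)$, and a remainder that is small in $[\,\cdot\,]$. Since $\overline V\ge c$, we obtain
\[
\Vert\tilde g\Vert_\infty\le C|h|+C[G]\,.
\]
If $n=0$, then $[G]=o(1)\Vert\delta_hu\Vert_\infty$ as $h\to0$, and this term is absorbed. If $n\ge1$, then $G$ is a sum of terms $\varrho^{-2}(\delta_h\partial^{n_1}u)\,\partial^{n_2}u\,\partial^{n_3}u$, with some factors translated, where $n_1<n$ and $n_1+n_2+n_3=n$. For $n\ge2$ each term is $O(h)$ by the induction hypothesis. For $n=1$, the bound $|\delta_hu|\le C\min\{|h|,y\}$ first gives $[G]\le C|h|^{1/2}$. Hence $|\partial u|\le Cy^{1/2}$, and this improves the bound to $[G]\le C|h|$. This proves \eqref{eq:ind}.

By Lemma~\ref{lem:smooth} the solution is admissible. Multiplying \eqref{eq:u} by $u$ gives $\iint(\partial_su)^2\ge\Vert u\Vert_*^4=\Lambda^{-2}\ge C_q^{-2}$. With \eqref{eq:E}, this completes the proof of Theorem~\ref{thm:rat}.

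\section{Irrational frequencies}\label{sec:irr}
In this section $k$ is any odd number and $\omega\ge1$. The constants $C$ depend only on a lower bound for $\omega/k$.

\subsection{Reduction to a sequence space}
For a small $\eps>0$ write
\[
u=\Big(\frac{16\eps}{3\pi}\Big)^{1/2}v\,,\qquad v=\sum_{\nu\in\Gamma}v_\nu(y)\cos\nu s\,,\qquad\frac{16}{3\pi}\,b\,v^3=\sum_{\nu\in\Gamma}F_\nu(y)\cos\nu s\,,
\]
where $b=\one_{y<Y}\varrho^{-2}$ on $(0,\infty)$. Put $\jp\nu=\max\{1,\nu\}$. Then \eqref{eq:u} follows from
\begin{gather}
v_\nu=c_\nu\sin\nu y+\eps K_\nu^0F_\nu\,,\label{eq:v}\\
\mu_\nu c_\nu=\mathcal N_\nu\,,\qquad\mu_\nu=\frac{\jp\nu}\eps\tan\nu Y\,,\qquad\mathcal N_\nu=\frac{\jp\nu}\nu\int_0^\infty F_\nu\sin\nu y\,dy\,.\label{eq:c}
\end{gather}
Equation~\eqref{eq:c} is the boundary condition at $Y$. It means $c_\nu=0$ if $\mu_\nu=\infty$. For $\sigma\ge0$ let
\[
|c|_\sigma=\sum_\nu\jp\nu^{1/2}e^{\sigma\nu}|c_\nu|\,.
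\]
Define $|v|_\sigma$ in the same way, with $\sup_y|v_\nu(y)|/\min\{1,\jp\nu y\}$ in place of $|c_\nu|$. Put $\ell=\log3k$ and
\[
\mathcal N^0_\nu(c)=\frac{\jp\nu}\nu\sum_{\nu_1+\nu_2-\nu_3=\nu}\min\{\nu,\nu_1,\nu_2,\nu_3\}\,c_{\nu_1}c_{\nu_2}c_{\nu_3}\,.
\]

\begin{lemma}\label{lem:red}
Let $\eps\ell^2$ be small. For complex $|c|_\sigma\le10$, Eq.~\eqref{eq:v} has a unique solution with $|v|_\sigma\le11$. It is holomorphic in $c$ and within $C\eps\ell$ of $\sum c_\nu\sin\nu y\cos\nu s$. In the norm $|\cdot|_\sigma$, the map $\mathcal N(c)$ and its Lipschitz constant in $\omega$ are bounded by $C$. The part of $\mathcal N-\mathcal N^0$ with $\nu\ge1$ is bounded by $C(\eps\ell^2+\omega^{-1})$.
\end{lemma}
\begin{proof}
For $1\le\nu_1\le\nu_2$ we have
\[
\int_0^\infty\min\{1,\nu_1y\}\min\{1,\nu_2y\}\frac{dy}{y^2}=\nu_1\Big(2+\log\frac{\nu_2}{\nu_1}\Big)\le2\sqrt{\nu_1\nu_2}\,.
\]
Apply this to the two lowest of three interacting harmonics, and let the highest one carry the weight $\jp\nu^{1/2}$ of the output. This bounds the trilinear maps $v\mapsto(K_\nu^0F_\nu)$ and $v\mapsto(\mathcal N_\nu)$ by $C$ on the outputs $\nu\ge1$. For $\nu<1$ use $|K_\nu^0|\le\min\{1,y\}\min\{1+y',k\}$ and $|\sin\nu y'|/\nu\le\min\{y',k\}$, which give the bound $C\ell$. So \eqref{eq:v} is solved by contraction, and replacing $v$ by its linear part changes $\mathcal N$ by $O(\eps\ell^2)$.

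Next, $\Vert b-y^{-2}\Vert_{L^1}\le C/\omega$, and $b$ is Lipschitz in $\omega$ for the $L^1$ distance, with constant $C/\omega^2$. Replacing $b$ by $y^{-2}$ therefore costs $O(1/\omega)$ for $\nu\ge1$ and $O(k/\omega)$ for $\nu<1$, and the Lipschitz bound follows in the same way. What remains is $\mathcal N^0$, which is bounded. Indeed, $\int_0^\infty y^{-2}\prod_{i=1}^4\sin\nu_iy\,dy$ equals $\frac\pi4\min_i\nu_i$ if $\nu_1+\nu_2=\nu_3+\nu_4$, and it vanishes if $\nu_1+\nu_2+\nu_3=\nu_4$.
\end{proof}

\subsection{Choice of parameters}
We choose, in this order, a small $p_0>0$, a large $H$, an odd $M$ with $M^2>10H$, a large integer $R_0$, and finally a large integer $a$ in case~(I) or $k$ in case~(II). Each case specifies an interval $J$ of values of $\omega$, a finite set $\mathcal C\subset\Gamma$, and an approximate solution $c^0$, written in terms of the unit sequences $e_\nu$.
\begin{enumerate}
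\item[(I)] Take $k=1$, $\alpha=(R_0+\sqrt2)^{-1}$ and $\eps=\pi\alpha$. Let
\[
J=\{|\omega/2-a-\alpha|\le a^{-3/4}\}\,,\qquad\mathcal C=\{1,3,\dots,M\}\,,\qquad c^0=e_1\,.
\]
\item[(II)] Take $a,k$ as in Theorem~\ref{thm:two}. Choose $R\in[R_0,R_0+2)$ such that $kR$ is an odd integer and $kRa\equiv-1\pmod k$. Let $\eps=\pi/(kR)$, and parametrise $J$ by
\[
\omega/2=a+\beta/k\,,\qquad1/\beta=R-p/R\,,\qquad|p-3|\le p_0\,.
\]
Let $\mathcal C=\{m,mR:m=1,3,\dots,M\}$ and $c^0=e_1+R^{-1/2}e_R$.
\end{enumerate}
In case~(II) every $\nu\in\Gamma$ has the form $mR+n$ with integers $m,n$, and
\begin{equation}\label{eq:phase}
\nu\omega/2\equiv(\nu\beta-m)/k=\beta(n+mp/R)/k\pmod1\,.
\end{equation}
On $\mathcal C$ we therefore have $\mu_m=m^2+o(1)$ in both cases, and $\mu_{mR}=pm^2+o(1)$ in case~(II). Here and below $o(1)$ denotes quantities made arbitrarily small by the last two choices.

\subsection{Construction of the solutions}
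Fix $\kappa\in(0,\frac12]$ and put $\eta_\nu=\exp(-\nu^{\kappa/4})$. Let $L$ be large in terms of $\kappa$ and $H$, with $L^{\kappa/2}\ge2\max\mathcal C$. Define
\[
\mathcal S(\omega)=\{\nu\in\Gamma\setminus\mathcal C:|\mu_\nu|\le5H\}\,.
\]
We say that $\omega\in J$ satisfies condition $(\ast)$ if $\mathcal S(\omega)\subset[L,\infty)$ and $\nu-\nu'\ge\nu^\kappa$ for all $\nu'<\nu$ in $\mathcal S(\omega)$.

\begin{lemma}\label{lem:sd}
For each $\nu\ge L$ one can remove an interval of length $\eps\eta_\nu$ from each component of $\{\omega\in J:|\mu_\nu|<H\}$ so that the following holds. For every remaining $\omega$ that satisfies $(\ast)$, Eq.~\eqref{eq:main} with $\Omega=\omega/k$ has an admissible solution with $E\ge\eps\omega^2/C$. In case~\textup{(II)} its minimal period is $2\pi$.
\end{lemma}
\begin{proof}
\emph{Step 1: the regular part.} Put $G_\nu=1/\mu_\nu$ on $\mathcal C$ and $G_\nu=\mu_\nu/\max\{\mu_\nu^2,H^2\}$ elsewhere. Let $\chi_\nu=1-\mu_\nu G_\nu\in[0,1]$, which vanishes on $\mathcal C$ and wherever $|\mu_\nu|\ge H$. We first solve
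\begin{equation}\label{eq:reg}
c-G\mathcal N(c)=z
\end{equation}
in the norms $|\cdot|_\sigma$ with $0\le\sigma\le1/\max\mathcal C$. Up to a holomorphic error of size $O(1/H)+o(1)$, the left-hand side is $\Phi(c)=c-\one_{\mathcal C}G\mathcal N^0(c)$.

The derivative $\Phi'(c^0)$ is block triangular, with the identity as its block outside $\mathcal C$. We compute its block on $\mathcal C$ in case~(II), in the coordinates $\nu^{1/2}c_\nu$. Distinct sites $\nu,\nu'$ are coupled only if $|\nu-\nu'|=R-1$ or $\nu+\nu'\in\{2,R+1,2R\}$. Within $\mathcal C$ this happens only for the pair $\{1,R\}$. Up to $O(p_0)+o(1)$ we have $\Phi(c^0)=0$, and the block consists of
\[
\begin{pmatrix}-2&0\\-4/3&-2/3\end{pmatrix}\text{ on }\{1,R\}\,,\qquad1-\frac2{m^2}\text{ at }m\,,\qquad1-\frac4{3m^2}\text{ at }mR\qquad(m\ge3)\,.
\]
In case~(I) only the entries $-2$ and $1-2/m^2$ occur. Thus $\Phi'(c^0)^{-1}$ is bounded by $C$.

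By the inverse function theorem there is $r>0$, independent of $H$, $M$ and $R_0$, such that \eqref{eq:reg} has a unique solution near $c^0$ for complex $|z|_\sigma\le r$. It is holomorphic in $z$, real for real $z$, and satisfies $|c-c^0|_\sigma\le\frac12$. Put $\mathcal M(z)=\mathcal N(c)$.

Outside $\mathcal C$ we have $|\partial_\omega G_\nu|\le C\jp\nu^2/(\eps H^2)$, and on $\mathcal C$ we have $|\partial_\omega G_\nu|\le C\nu^2/\eps$. (Bounds on $\partial_\omega$ mean Lipschitz bounds.) Hence, if $\nu\ge H\max\mathcal C$, $\sigma\ge1/\nu$ and $|z|_\sigma\le r$,
\begin{equation}\label{eq:M}
|\mathcal M(z)|_\sigma\le C\,,\qquad|\partial_\omega\mathcal M(z)|_{\sigma-1/\nu}\le\frac{C\nu^2}{\eps H^2}\,.
\end{equation}
The first bound also holds for $\sigma=0$. To obtain \eqref{eq:c}, it suffices to find $z$ supported in $\mathcal S=\mathcal S(\omega)$ with $\mu_\nu z_\nu=\chi_\nu\mathcal M_\nu(z)$ for $\nu\in\mathcal S$.

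\emph{Step 2: the singular part.} Assume $(\ast)$. Put $r_\nu=\exp(-\nu^{1-\kappa/2})$ and $\sigma_\nu=(\nu-\frac12\nu^\kappa)^{-\kappa/2}$, so that $1/\nu\le\sigma_\nu\le1/\max\mathcal C$ for $\nu\ge L$. For $\nu'<\nu$ in $\mathcal S$, the mean value theorem gives
\begin{equation}\label{eq:gain}
r_{\nu'}e^{\sigma_\nu\nu'}\le\eta_{\nu'}^{10}\,,\qquad e^{-\sigma_\nu\nu}\le r_\nu\eta_\nu^{10}\,,\qquad r_\nu\le r_{\nu'}\eta_\nu^{10}\,.
\end{equation}
Indeed, the gain in the exponent is at least a constant times $\nu'^{\kappa/2}$ in the first inequality and $\nu^{\kappa/2}$ in the others. The second inequality holds for every $\nu\ge L$.

Let $\Vert z\Vert_{\mathcal S}=\sup_\nu|z_\nu|/r_\nu$, and let $z_{<\nu}$ be the part of $z$ below $\nu$. For complex $\Vert z\Vert_{\mathcal S}\le2$ write
\[
\mathcal M_\nu(z)=\Sigma_\nu z_\nu+\mathcal R_\nu(z)\,,\qquad\Sigma_\nu=(\partial_{z_\nu}\mathcal M_\nu)(z_{<\nu})\,.
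\]
By \eqref{eq:gain}, $|z_{<\nu}|_{\sigma_\nu}\le r/2$. So \eqref{eq:M} gives $|\mathcal M_\nu(z_{<\nu})|\le Ce^{-\sigma_\nu\nu}$. Now switch on the variables $z_{\nu''}$, $\nu''\ge\nu$, in increasing order. For each of them use \eqref{eq:M} with $\nu''$ in place of $\nu$ and $\sigma=1/\nu''$, together with Cauchy's estimate on the disc $|z_{\nu''}|\le r/(2e\sqrt{\nu''})$. This gives
\begin{gather*}
|\Sigma_\nu|\le C\,,\qquad|\partial_\omega\Sigma_\nu|\le\frac{C\nu^2}{\eps H^2}\,,\\
|\mathcal R_\nu|+\eps|\partial_\omega\mathcal R_\nu|\le C\nu^3\big(e^{-\sigma_\nu\nu}+r_\nu^2\big)+C\sum_{\nu''>\nu}\nu''^3r_{\nu''}\le r_\nu\eta_\nu^9\,.
\end{gather*}
Set $A_\nu=\mu_\nu-\chi_\nu\Sigma_\nu$, and on the real ball $\Vert z\Vert_{\mathcal S}\le1$ define
\[
\mathcal T_\nu(z)=\frac{\chi_\nu A_\nu\,\mathcal R_\nu(z)}{\max\{A_\nu^2,\eta_\nu^2\}}\,.
\]
By Cauchy's estimates, $\mathcal T_\nu$ and its Lipschitz constant are at most $r_\nu\eta_\nu^6$. So $\mathcal T$ is a contraction, with a fixed point $z(\omega)$. This solves \eqref{eq:c} provided that
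\begin{equation}\label{eq:mel}
|A_\nu|\ge\eta_\nu\quad\text{for all }\nu\in\mathcal S\text{ with }|\mu_\nu|<H\,.
\end{equation}

\emph{Step 3: the removed intervals.} Let $\omega,\omega'$ satisfy $(\ast)$, lie in one component of $\{|\mu_\nu|<H\}$, and both violate \eqref{eq:mel} at $\nu$. Put $\Delta=\nu^2|\omega-\omega'|/\eps$. Then $\frac\pi2\Delta\le|\mu_\nu(\omega)-\mu_\nu(\omega')|\le2H$. For $\nu'<\nu$ we have $|\partial_\omega\mu_{\nu'}|\le2\nu^2/\eps$ as long as $|\mu_{\nu'}|\le5H$. So if $|\mu_{\nu'}|<H$ at one point between $\omega$ and $\omega'$, then $|\mu_{\nu'}|\le5H$ at all of them. In particular $z_{<\nu}(\omega')$ is supported in $\mathcal S=\mathcal S(\omega)$.

Restrict $\mathcal T$ to the sites of $\mathcal S$ below $\nu$. This restriction is a contraction, and it is Lipschitz in the parameter with constant $1/(2\eps)$. The sequences $z_{<\nu}(\omega)$ and $z_{<\nu}(\omega')$ are its fixed points, for the respective parameters, up to errors $\eta_\nu^8$. Indeed, by \eqref{eq:gain} the omitted variables change $\mathcal R_{\nu'}$ by at most $r_{\nu'}\eta_\nu^9$. Therefore
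\[
\Vert z_{<\nu}(\omega)-z_{<\nu}(\omega')\Vert_{\mathcal S}\le\Delta/\nu^2+\eta_\nu^7\,.
\]
The two values of $\Sigma_\nu$ thus differ by at most $C\Delta/H^2+C\eta_\nu^7$. Those of $\chi_\nu$ differ by at most $2|\mu_\nu(\omega)-\mu_\nu(\omega')|/H$. As $H$ is large, the two values of $A_\nu$ differ by at least $\Delta-\eta_\nu$. Hence $\Delta\le3\eta_\nu$, and $|\omega-\omega'|\le\eps\eta_\nu$. So one interval of this length covers all failures of \eqref{eq:mel} at $\nu$ in the given component.

\emph{Step 4: properties of the solution.} For large $\nu$ and $\sigma=\nu^{-\kappa/2}$ we have $|z_{<\nu/2}|_\sigma\le r$, while $|z-z_{<\nu/2}|_0$ decays faster than any power of $\nu$. Since $v$ is Lipschitz in $z$ for the norm $|\cdot|_0$, the part of $v$ above the frequency $\nu$ decays faster than any power too. So Lemma~\ref{lem:smooth} applies.

We have $v_1=c_1\sin y+O(\eps\ell)$ with $|c_1|\ge\frac12$, and \eqref{eq:E} gives the bound on $E$. In case~(II), likewise, $v_R\ne0$. Then $w$ contains both $\cos k\tau$ and $\cos kR\tau$. The integers $k$ and $kR$ are coprime, so the minimal period is $2\pi$.
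\end{proof}

\subsection{Verification of condition \texorpdfstring{$(\ast)$}{(*)} and conclusions}
We use throughout that $|\mu_\nu|\ge\pi\jp\nu\dz{\nu\omega/2}/\eps$.

\begin{proof}[Proof of Theorem \ref{thm:one}]
Take case~(I), with $\omega=\Omega$ and $L=a^{1/4}$. Since $\dz{j\sqrt2}\ge1/(3j)$ for $j\ge1$, we have $\dz{l\alpha}\ge\min\{l\alpha,1/(6l)\}$. Hence, for $\omega\in J$ and all integers $1\le l\le L$,
\[
l\dz{l\omega/2}\ge\tfrac12\alpha\min\{l^2,R_0/6\}\,.
\]
This gives $\mathcal S\subset[L,\infty)$. Let $l'<l$ lie in $\mathcal S$ and put $m=l-l'$, so that $\dz{m\omega/2}\le10H\alpha/l'\le1/l'$. The last display implies $m\ge a^{1/4}/(20H)$, and the hypothesis of the theorem implies $am\ge l'^{1/\vartheta}$. Together they give $m^5\ge(20H)^{-4}l'^{1/\vartheta}$, so $m\ge l^\kappa$ for large $a$. Thus $(\ast)$ holds. For $l\ge L$ the set $\{|\mu_l|<H\}$ has at most $l$ components in $J$, and Lemma~\ref{lem:sd} completes the proof.
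\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Take case~(II), with $\kappa=\frac12$ and $L=R^5$, and write $H'=5H$. Discard those $p$ for which
\[
\dz{mp/R}\le\frac{2H'}{mR}\ \text{ for some }\frac R8<m\le2R^4\,,\quad\text{or}\quad\dz{mp/R}\le\frac{12H'}{(mR)^2}\ \text{ for some }m\ge1\,.
\]
The set $\{p\in[2,4]:\dz{mp/R}\le t\}$ has measure at most $4t(1+R/m)$. So the discarded set has measure $O(HR^{-1}\log R)$.

Let $p$ be a remaining value and $\nu\in\mathcal S$. Replacing $(m,n)$ by $(m+k,n-kR)$ changes the right-hand side of \eqref{eq:phase} by $-1$. So we can write $\nu=mR+n$ in such a way that this side has modulus $\dz{\nu\omega/2}$. As $R\beta>1$, we get
\[
\jp\nu\,|n+mp/R|\le H'\,.
\]
Suppose that $|m|\le R/8$. If $n\neq0$, then $\jp\nu|n|\le2H'$, so $|m|R\le4H'$ and $m=0$. Thus $\nu=n$ with $n^2\le H'$, or $\nu=mR$ with $pm^2\le H'$. In both cases $\nu\in\mathcal C$, which is excluded. Hence $|m|>R/8$. Now $\nu=m(R-p/R)+O(H)$, so $m>0$, $mR/2\le\nu\le2mR$ and $\dz{mp/R}\le2H'/(mR)$. This forces $m>2R^4$, and so $\nu\ge L$.

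Suppose next that $\nu'<\nu$ lie in $\mathcal S$ and $\nu-\nu'<\sqrt\nu$. Subtracting their representations gives $\nu-\nu'=mR+n$ with $|n+mp/R|\le3H'/\nu$. Then $m\ge1$ and $mR\le2\sqrt\nu$, so $p$ would have been discarded. Thus $(\ast)$ holds.

The components in Lemma~\ref{lem:sd} correspond to pairs $(m,n)$ with $m\ge R^4/2$, and there are at most $m$ values of $n$ for each $m$. Since $d\omega/dp\ge2/(kR^3)$, the removed values of $p$ have measure at most $\sum_{m\ge R^4/2}2R^2m\exp(-m^{1/8})$. For large $R_0$ a set of $p$ of measure at least $p_0$ is left. The corresponding frequencies $\Omega=2a/k+2\beta/k^2$ lie in the stated interval and have measure at least $2p_0R^{-3}k^{-2}$. Finally $\eps\omega^2=\pi\Omega^2k/R$, which gives the bound on the energy.
\end{proof}

\appendix
\section{Coefficients of the powers of \texorpdfstring{$Q_0$}{Q0}}

The function $Q_0(Z)=\frac12\log\frac{Z+1}{Z-1}$ is odd, holomorphic outside $[-1,1]$, and $O(1/Z)$ at infinity. Its powers therefore have Neumann expansions $Q_0^n=\sum_{j\in N_n}(2j+1)\lambda_j^{(n)}Q_j$, which converge outside $[-1,1]$. For $n\ge2$ put
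\[
\beta_n=\inf_{j\in N_n}j(j+1)\lambda_j^{(n)}\,,\qquad S_n=\sup_{j\in N_n}\lambda_j^{(n)}\,,\qquad S_n'=\sup_{j\in N_n}\frac{\lambda_j^{(n)}}{j(j+1)}\,.
\]

\begin{lemma}\label{lem:coef}
For each $n$ the numbers $\lambda_j^{(n)}$, $j\in N_n$, are positive and bounded, except that $\lambda^{(1)}_j=0$ for $j>0$. Moreover,
\[
\beta_2=2\,,\quad\beta_3=9\,,\quad S_2=1\,,\quad S_4=\tfrac52\,,\quad S_6<10.8\,,\quad S_6'=\tfrac{21}{80}\,,\quad S_9'<2.07\,.
\]
\end{lemma}
\begin{proof}
We have $(Z^2-1)(Q_0^n)'=-nQ_0^{n-1}$, and $(2j+1)(Z^2-1)Q_j'=j(j+1)(Q_{j+1}-Q_{j-1})$ for $j\ge1$. Comparing coefficients gives, for $n\ge2$,
\begin{equation}\label{eq:rec}
(j+1)(j+2)\lambda_{j+1}^{(n)}=(j-1)j\,\lambda_{j-1}^{(n)}+n(2j+1)\lambda_j^{(n-1)}\,.
\end{equation}
This shows positivity, and that $j(j+1)\lambda_j^{(n)}$ is nondecreasing in $j$. It also gives $\lambda_j^{(2)}=2/(j(j+1))$ and the following values.
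\[
\begin{array}{c|cccc}
&j=n-1&j=n+1&j=n+3&j=n+5\\\hline
n=3&3/2&5/8&7/20&0.2264\ldots\\
n=4&5/2&7/4&101/80&0.9566\ldots\\
n=5&35/8&35/8&495/128&3.357\ldots\\
n=6&63/8&165/16&10.799\ldots&10.56\ldots
\end{array}
\]
By \eqref{eq:rec}, $\lambda_{j+1}^{(n)}$ is a convex combination of $\lambda_{j-1}^{(n)}$ and $\frac n2\lambda_j^{(n-1)}$. So each row is bounded. Moreover, if $\lambda_{j+1}^{(n)}\le\lambda_{j-1}^{(n)}$ and $\lambda_{j+2}^{(n-1)}\le\lambda_j^{(n-1)}$, then $\lambda_{j+3}^{(n)}\le\lambda_{j+1}^{(n)}$. By induction each row of the table is nonincreasing from its third entry on. This gives all the constants except $S_9'$.

Finally, $4(2j+1)j(j+1)\le(j+1)^2(j+2)^2-(j-1)^2j^2$. Summing \eqref{eq:rec} therefore gives $S_n'\le\frac n4S_{n-1}'$, and so $S_9'\le\frac{7\cdot8\cdot9}{64}\cdot\frac{21}{80}<2.07$.
\end{proof}

\end{document}
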